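\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{K-stability of Thom--Sebastiani sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mt}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\coker}{coker}

\begin{document}

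\begin{abstract}
We prove a Thom--Sebastiani theorem for K-stability. A cone $\{f_1(x_1)+\dots+f_r(x_r)=0\}$, with a rational or irrational Reeb field, is K-semistable exactly when $r$ explicit numbers are non-negative and $r$ pairs, each involving one summand, are K-semistable. This leads to a formula for the normalized volume of the sum of two arbitrary function germs. As an application, for $m\geq2$ and $k\geq1$ there is a Sasaki--Einstein manifold homeomorphic to the connected sum of $k$ copies of $S^m\times S^{m+1}$ if and only if $mk$ is even.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in Sasakian geometry asks which links of singularities carry Einstein metrics. Martelli--Sparks--Yau \cite{MSY} showed that the Reeb field of such a metric minimizes volume, and Gauntlett--Martelli--Sparks--Yau \cite{GMSY} found further obstructions, among them the Lichnerowicz bound. Collins--Sz\'ekelyhidi \cite{CS1} explained volume minimization and the Lichnerowicz bound through K-semistability, which they defined for arbitrary Reeb fields. They later proved that K-polystability is equivalent to existence \cite{CS2}. Through Li's normalized volume \cite{Li}, the theory now applies to every klt singularity.

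Deciding whether a given singularity is stable remains difficult. Since the work of Boyer--Galicki--Koll\'ar \cite{BGK}, links of weighted homogeneous polynomials have been a main source of examples. Sharp answers are known in the presence of large symmetry groups: for torus actions of complexity one \cite{CS2}, and for the polynomials $\sum x_i^{a_i}$, by Liu--Sano--Tasin \cite{LST}. Related results cover cyclic covers \cite{LZ}, general complete intersections \cite{CDD}, and certain weighted hypersurfaces \cite{CFST}.

The classical way to build a singularity from simpler ones is to add functions of separate variables. The monodromy of the sum is a tensor product \cite{ST}, and log canonical thresholds add, up to the ceiling $1$ \cite{DK}. In this paper we find the corresponding rule for K-stability.

For $i=1,\dots,r$, with $r\geq2$, let $(Y_i,\Delta_i,\xi_i)$ be a Fano cone of dimension $n_i$, with $\Delta_i$ a $\Q$-divisor. Let $A_i$ be the log discrepancy of $\xi_i$. The basic example is $\C^{n_i}$ with positive weights, and then $A_i$ is the sum of the weights. Let $f_i\neq0$ be a homogeneous function of weight one on $Y_i$, with divisor $D_i$. The cone
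\[
W=\{f_1+\dots+f_r=0\}\subset Y_1\times\dots\times Y_r
\]
has dimension $n=\sum n_i-1$, and inherits a boundary $\Delta_W$ and a Reeb field $\xi$. Put
\[
\rho=\frac1n\Big(\sum A_i-1\Big),\qquad \theta_i=A_i-n_i\rho .
\]

\begin{thm}\label{main}
Suppose that $\rho>0$.
\begin{enumerate}
\item $(W,\Delta_W,\xi)$ is K-semistable if and only if, for every $i$, we have $\theta_i\geq0$ and $(Y_i,\Delta_i+\theta_iD_i,\xi_i)$ is K-semistable.
\item If the $\xi_i$ are rational, all $\theta_i>0$, and all these pairs are K-polystable, then $(W,\Delta_W,\xi)$ is K-polystable.
\end{enumerate}
\end{thm}

The summands thus interact only through the number $\rho$. Because irrational Reeb fields are allowed, we can pass from cones to arbitrary singularities. Write $\Theta$ for the normalized volume divided by $n^n$. For the cone over a Sasaki--Einstein manifold, this is the volume of the link divided by that of the round sphere. If a function $f\neq0$ vanishes at a klt point of $(Y,\Delta)$, let
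\[
\Theta_f(\theta)=\Theta(Y,\Delta+\theta\dv f),\qquad\theta\geq0 .
\]
This function is positive precisely for $\theta<\lct(f)$.

\begin{thm}\label{formula}
Let $f,g$ be two such functions, on any two klt singularities, and let $f\oplus g$ be their sum on the product. Put
\[
P(c)=\max\{\Theta_f(\theta_1)\Theta_g(\theta_2):\ \theta_1,\theta_2\geq0,\ \theta_1+\theta_2=c\}.
\]
Then for $0\leq c<1$,
\[
\frac{\Theta_{f\oplus g}(c)}{1-c}=\min_{0\leq c'\leq c}\frac{P(c')}{1-c'} .
\]
If $W=\{f\oplus g=0\}$, with its induced boundary, is klt, then
\[
\Theta(W,\Delta_W)=\inf_{0\leq c<1}\frac{P(c)}{1-c}.
\]
\end{thm}

Comparing the points where the two sides first vanish recovers the rule for log canonical thresholds. To our knowledge, no formula of this kind for the normalized volume was known.

The natural model for a proof is Zhuang's product theorem \cite{Z1}. From it we take the ideas of restricting sections to several general fibres and applying inversion of adjunction. The new difficulty is that the ring of $W$ is a tensor product over $\C[f_1]$ rather than over $\C$. Its weight spaces are staircases $\bigoplus e_jU_j$ with $U_1\supset U_2\supset\cdots$, and Zhuang's argument would need a basis compatible with three filtrations. Such a basis need not exist. We replace it by an inequality for determinants over a valued field, Lemma~\ref{stair}. The weights are then summed using the index character, as in \cite{MSY,CS1}.

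As a first application, Theorem~\ref{main} gives explicit inequalities for Sasaki--Einstein metrics on all sums of polynomials in one or two variables (Corollary~\ref{binary}). These supply enough examples to settle a topological existence question.

\begin{thm}\label{top}
Let $m\geq2$ and $k\geq1$. There is a Sasaki--Einstein manifold homeomorphic to $\#k(S^m\times S^{m+1})$ if and only if $mk$ is even. In that case there is a homotopy sphere $\Sigma$, bounding a parallelizable manifold, such that $\Sigma\,\#\,k(S^m\times S^{m+1})$ carries Sasaki--Einstein metrics of arbitrarily small volume.
\end{thm}

The case $m=2$ is known, see \cite{BG,Ko,CS2}, and spheres are treated in \cite{LST}. Connected sums of $S^3\times S^4$ were recently treated by Jeong--Kim--Park--Won \cite{JKPW}. We do not identify $\Sigma$. Nor does Theorem~\ref{main} decide the stability of an indecomposable summand in three or more variables.

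Section 2 recalls the facts we need about cones and normalized volumes. In section 3 we express K-semistability through the index character, and prove a version of it over a base. Section 4 contains the determinant inequality and the sufficiency statements of Theorem~\ref{main}. In section 5 we prove Theorem~\ref{formula} and deduce necessity. Section 6 gives the applications.

\section{Background}

\subsection{Polarized cones}
Boundaries are effective $\R$-divisors $\Delta$ on normal complex varieties, with $K_Y+\Delta$ $\R$-Cartier. We write $A_\Delta(v)$, or $A(v)$, for the log discrepancy of a valuation.

A \emph{polarized cone} $(Y,\Delta,\xi)$ is an affine pair, $Y=\Spec R$, with an action of a torus $T$ and a Reeb field $\xi\in\mt$. This means that $R=\bigoplus R_\alpha$ with $R_0=\C$, and $|\alpha|:=\alpha(\xi)>0$ for the other weights. It is a \emph{Fano cone} if $(Y,\Delta)$ is klt. Homogeneous always means $T$-homogeneous.

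Each $\eta\in\mt$ gives a valuation $\wt_\eta(g)=\min\{\alpha(\eta):g_\alpha\neq0\}$, whose log discrepancy $A(\eta)$ is linear in $\eta$. We call $\rho=A(\xi)/n$ the \emph{slope} of the cone, where $n=\dim Y$. More generally, a $T$-invariant valuation $u$, on $Y$ or on a product $B\times Y$, has a \emph{twist}
\[
g\mapsto\min_\alpha\big(u(g_\alpha)+\alpha(\eta)\big),
\]
of log discrepancy $A(u)+A(\eta)$. See \cite{LX}.

\subsection{The normalized volume}
For a valuation $v$ centred at a closed point $x$, let $\fa_\lambda(v)=\{v\geq\lambda\}$ and $\vol(v)=\lim n!\,\lambda^{-n}\ell(\cO_x/\fa_\lambda(v))$. Set
\[
\Theta(Y,\Delta)=n^{-n}\inf_vA(v)^n\vol(v)
\]
if the pair is klt at $x$, and $\Theta=0$ otherwise. For a cone, $x$ is the vertex. We say that $(Y,\Delta,\xi)$ is \emph{K-semistable} if it is a Fano cone and
\[
\Theta(Y,\Delta)=\rho^n\vol(\xi),\qquad \vol(\xi):=\vol(\wt_\xi).
\]
By \cite{LX}, this agrees with the definition by test configurations.

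Call a quasi-monomial valuation $v$ \emph{special} if $Y_0=\Spec\gr_v\cO_x$, with the induced boundary $\Delta_0$ and Reeb field $\xi_v$, is a Fano cone. Then $\xi_v$ has the same log discrepancy and volume as $v$. Products of special valuations are special.

\begin{thm}\label{known}
Let $x\in(Y,\Delta)$ be klt, of dimension $n$.
\begin{enumerate}
\item \cite{Liu} $n^n\Theta=\inf\lct(\fa)^ne(\fa)$, over $\fm_x$-primary ideals. The valuation ideals of a minimizing valuation form a minimizing sequence.
\item \cite{Bl,Xu,XZ1,XZ2,LX} There is a minimizing valuation, unique up to scale. It is special, and its cone is K-semistable.
\item \cite{LX,BL} If $v$ is special, $f\neq0$ and $\theta\geq0$, then
\[
\Theta(Y,\Delta+\theta\dv f)\geq\Theta(Y_0,\Delta_0+\theta\dv\ini_vf).
\]
\item \cite{LLX} If $D\ni x$ is Cartier and $(Y,\Delta+D)$ is plt, then
\[
\Theta(D,\Delta_D)=\lim_{c\to1}\frac{\Theta(Y,\Delta+cD)}{1-c}.
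\]
\end{enumerate}
\end{thm}

For real coefficients in (2), see \cite{HLQ,Z3}. We also use that $\lim k^{-n}e(\fa_k)=\lim n!\,k^{-n}\ell(\cO_x/\fa_k)$ for graded sequences of primary ideals \cite{Cu}.

\section{The Index Character and K-semistability}

The index character of a cone is $F(\tau)=\sum_\alpha e^{-\tau|\alpha|}\dim R_\alpha$. It is meromorphic at $\tau=0$, with leading term $\vol(\xi)\tau^{-n}$ \cite{CS1}. Hence $-\tau F'/F\to n$, and $\tau^2F''/F$ is bounded, as $\tau\to0^+$.

Let $G$ be a diagonalizable group of automorphisms of $(Y,\Delta)$ with identity component $T$, and write $R=\bigoplus R_\gamma$ for its weight decomposition. For a valuation $v$ and a finite-dimensional space $U$ of functions, let $w_v(U)$ be the maximum of $\sum v(g_i)$ over bases of $U$. Define
\[
S_G(v)=\limsup_{\tau\to0^+}\frac{\tau}{F(\tau)}\sum_\gamma e^{-\tau|\gamma|}w_v(R_\gamma),\qquad S=S_T .
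\]
If $v$ is $G$-invariant, then $S_G(v)=S(v)$. Since $S(\wt_\xi)=n$, twisting by a multiple of $\xi$ does not change $A-\rho S$.

\begin{lem}\label{jensen}
Let $(a_b,\lambda_b)$ be a countable family of pairs of non-negative numbers, and let $E_\tau$ denote the mean with weights $e^{-\tau a_b}$. Suppose that, as $\tau\to0^+$,
\[
\sum e^{-\tau a_b}\sim V\tau^{-m},\qquad\sum e^{-\tau\lambda_b}\sim V'\tau^{-m},\qquad\tau E_\tau(a)\to m .
\]
If $m>0$ and $\limsup\tau E_\tau(\lambda)\leq S$, with $S>0$, then $V'\geq(m/S)^mV$.
\end{lem}

\begin{proof}
Put $\sigma=m/S$. Jensen's inequality gives
\[
\sum e^{-\sigma\tau\lambda_b}\geq\exp\big(\tau E_\tau(a)-\sigma\tau E_\tau(\lambda)\big)\sum e^{-\tau a_b}.
\]
Now let $\tau\to0$.
\end{proof}

\begin{prop}\label{criterion}
A Fano cone is K-semistable provided that $A(v)\geq\rho S_G(v)$ for every $T$-invariant divisorial valuation $v$ centred at the vertex.
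\end{prop}

\begin{proof}
By uniqueness the minimizer is $G$-invariant. So in Theorem~\ref{known}(1) we may restrict to $G$-invariant ideals $\fa$. A divisor $v$ computing $\lct(\fa)$ on an equivariant log resolution is $T$-invariant, since $T$ is connected.

Take a basis of $R$ consisting of $G$-eigenvectors and compatible with the powers of $\fa$. The $\fa$-adic order $\lambda_b$ of a basis element $b$ is at most $v(b)/v(\fa)$. Lemma~\ref{jensen} therefore applies with $m=n$, $V'=e(\fa)$ and $S=\lct(\fa)/\rho$. It gives $\lct(\fa)^ne(\fa)\geq(n\rho)^n\vol(\xi)$.
\end{proof}

We need the converse over a base. Let $B$ be a variety and $K=\C(B)$. Let $u$ be a $T$-invariant divisorial valuation on $B\times Y$, non-negative on $R$. Its restriction $u_B$ to $K$ is divisorial or trivial, with valuation ring $\cO$ and residue field $\kappa$. Put $A(u/B)=A(u)-A(u_B)$, which does not depend on the model of $B$.

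The images of the sets $\{g\in\cO\otimes R_\alpha:u(g)\geq\lambda\}$ filter $\kappa\otimes R_\alpha$. This is the relative filtration of Blum--Xu \cite{BX}. Let $w_{u/B}(R_\alpha)$ be the sum of its jumping numbers, and define $S(u/B)$ from these sums as above. A family $g_i$ is \emph{orthogonal} if $u(\sum c_ig_i)=\min u(c_ig_i)$ for all $c_i\in K$.

\begin{prop}\label{relative}
Suppose that $(Y,\Delta,\xi)$ is K-semistable. Then $\cO\otimes R_\alpha$ has an orthogonal $\cO$-basis whose values are the jumping numbers, and
\[
\rho\,S(u/B)\leq A(u/B).
\]
\end{prop}

\begin{proof}
Let $u'$ be a valuation extending a positive multiple of $u_B$ and non-negative on $R$. Let $\fb\subset\cO\otimes R$ be an ideal with non-zero reduction $\bar\fb\subset\kappa\otimes R$. Then
\begin{equation}\label{adj}
u'(\fb)\,\lct(Y_\kappa,\Delta;\bar\fb)\leq A(u'/B).
\end{equation}
If $u_B$ is trivial this is the definition of the threshold. Otherwise $A(u'/B)$ is the log discrepancy of $u'$ for the pair $(\Spec\cO\times Y,\,Y_\kappa+\Delta)$, and \eqref{adj} is inversion of adjunction \cite[Theorem 5.50]{KM}.

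A non-zero function of weight $\alpha$ has order $O(|\alpha|)$ at the vertex. By Izumi's inequality \cite{Li}, its threshold is at least $1/(C|\alpha|)$. So \eqref{adj} bounds the jumping numbers on $R_\alpha$ by $C'|\alpha|$.

Choose a basis of $\kappa\otimes R_\alpha$ compatible with the filtration. Lift it to an $\cO$-basis $g_i$ whose values are the jumping numbers $\lambda_i$. Suppose that $u(\sum c_ig_i)>\min u(c_ig_i)$. Discard the terms not attaining the minimum, and rescale so that $\min u(c_i)=0$. The terms with $u(c_i)=0$ then share one value $\lambda$ of $\lambda_i$, and their reductions have a non-zero combination of level greater than $\lambda$. This contradicts compatibility, so the $g_i$ are orthogonal.

For $\epsilon>0$, let $u'$ be the twist of $\epsilon u$ by $\xi$. Then $A(u'/B)=n\rho+\epsilon A(u/B)$. The reductions $\bar\fb_k$ of the ideals $\{u'\geq k\}$ form a graded sequence of primary ideals, with jumping numbers $|\alpha|+\epsilon\lambda_i$. Let $V_\epsilon=\lim k^{-n}e(\bar\fb_k)$. Theorem~\ref{known}(1) applies to $\bar\fb_k$, by specializing to a general closed point of a model of $\kappa$. Together with \eqref{adj}, it gives
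\[
\big(n\rho+\epsilon A(u/B)\big)^nV_\epsilon\geq(n\rho)^n\vol(\xi).
\]
On the other hand, $V_\epsilon=\lim\tau^n\sum e^{-\tau(|\alpha|+\epsilon\lambda_i)}$. Using $e^{-y}\leq1-y+y^2/2$ and $\lambda_i\leq C'|\alpha|$, we get
\[
V_\epsilon\leq\vol(\xi)\big(1-\epsilon S(u/B)+C''\epsilon^2\big).
\]
Comparing the terms of order $\epsilon$ finishes the proof.
\end{proof}

Taking $B$ to be a point, we get $\rho S(v)\leq A(v)$ for all $T$-invariant divisorial valuations with a centre on a K-semistable cone.

Now let $f$ be homogeneous of weight one, let $v$ be such a valuation on any cone, and put $t=v(f)$. The ring $\gr_vR$ is a domain, so it is a free graded $\C[\ini_vf]$-module. Lifting a basis, we obtain homogeneous $e_j\in R$ such that the $e_jf^a$ form a basis of $R$ compatible with $v$. Summing geometric series gives
\begin{equation}\label{free}
\begin{aligned}
F^e(\tau)&:=\sum_je^{-\tau|e_j|}=(1-e^{-\tau})F(\tau),\\
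S^e(v)&:=\limsup_{\tau\to0^+}\frac{\tau}{F^e(\tau)}\sum_je^{-\tau|e_j|}v(e_j)=S(v)-t .
\end{aligned}
\end{equation}
In particular $S(v)\geq t$. On a K-semistable cone, it follows that
\begin{equation}\label{lich}
\lct(Y,\Delta;f)\geq\rho ,
\end{equation}
which is a form of the Lichnerowicz obstruction.

Finally we recall how polystability is detected. For rational $\xi$, the quantity $A-\rho S$ is the usual $\beta$-invariant of the quotient log Fano pair. The following is then contained in \cite{LWX,BX,Z2}.

\begin{thm}\label{poly}
Let $(Y,\Delta,\xi)$ be K-semistable, with $\xi$ and $\Delta$ rational.
\begin{enumerate}
\item If it is K-polystable and $T$ is a maximal torus of automorphisms, then every $T$-invariant divisorial valuation with $A=\rho S$ is $\wt_\eta$ for some $\eta\in\mt$. This remains true over any algebraically closed extension of $\C$.
\item If every $G$-invariant divisorial valuation centred at the vertex with $A=\rho S$ is $\wt_\eta$ for some $\eta\in\mt$, then it is K-polystable.
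\end{enumerate}
\end{thm}

\section{Sums of Polarized Cones}

We use additive norms on vector spaces over valued fields, always admitting orthogonal bases. Such a norm induces one on the top exterior power, the value of an orthogonal wedge being the sum of the values. This construction is additive for a subspace and its quotient, and commutes with extension of scalars; see \cite{BE}.

Keep the notation of Proposition~\ref{relative}. If $U=\varphi R_\alpha$ with $0\neq\varphi\in\C(Y)$, then $u$ is such a norm on $K\otimes U$. The wedge of any $\C$-basis of $U$ has value
\begin{equation}\label{shift}
w_{u/B}(U):=w_{u/B}(R_\alpha)+u(\varphi)\dim U .
\end{equation}

\begin{lem}\label{stair}
Let $U_1\supset\dots\supset U_J$ be spaces of this form. Let $e_1,\dots,e_J\in K$ have $\C$-linearly independent initial forms with respect to $u_B$. Then $V=\bigoplus e_jU_j\subset\C(B\times Y)$ satisfies
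\[
w_u(V)\leq\sum_j\big(u_B(e_j)\dim U_j+w_{u/B}(U_j)\big).
\]
\end{lem}

\begin{proof}
Let $\tilde K=\C(B^J)$, with the product $w$ of $J$ copies of $u_B$, and let $\iota_1,\dots,\iota_J:K\to\tilde K$ be the embeddings. Extending scalars along $\iota_j$ turns $u$ into a norm $u_j$ on $\tilde K\otimes U_1$. Let
\[
\varepsilon_j:\tilde V:=\tilde K\otimes_\C V\to\tilde K\otimes U_1
\]
be the $\tilde K$-linear map induced by $\iota_j$. Fix a $\C$-basis $h_l$ of $V$, and let $N$ be the norm on $\tilde V$ for which the $h_l$ are orthogonal with values $u(h_l)$. Then $u_j\circ\varepsilon_j\geq N$ for every $j$.

Let $\delta_j=\det(\iota_b(e_a))_{a,b\leq j}$ and $\delta_0=1$. The antisymmetrization of the tensor product of the initial forms of $e_1,\dots,e_j$ is non-zero. Hence $w(\delta_j)=\sum_{a\leq j}u_B(e_a)$.

By Gaussian elimination there are elements $e_j'=1\otimes e_j-\sum_{a<j}c_{aj}\otimes e_a$, with $c_{aj}\in\tilde K$, such that
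\[
\varepsilon_b(e'_j)=0\quad(b<j),\qquad\varepsilon_j(e_j')=\delta_j/\delta_{j-1}.
\]
Since $U_j\subset U_a$ for $a<j$, we have $e_j'U_j\subset\tilde V$. Moreover, replacing each $e_j$ by $e_j'$ is a unipotent change of basis of $\tilde V$.

Let $\tilde V_j$ be the $\tilde K$-span of the $e_i'U_i$ with $i\geq j$. The map $\varepsilon_j$ kills $\tilde V_{j+1}$, and induces an isomorphism $\tilde V_j/\tilde V_{j+1}\to\tilde K\otimes U_j$ which does not decrease values. So the wedge of $e_j'$ times a $\C$-basis of $U_j$ has value at most
\[
w(\delta_j/\delta_{j-1})\dim U_j+w_{u/B}(U_j)
\]
in the quotient norm. Here $w(\delta_j/\delta_{j-1})=u_B(e_j)$. By additivity, these values sum to the $N$-value of the wedge of a $\C$-basis of $V$, which is $\sum u(h_l)$.
\end{proof}

In the rest of this section the boundaries may be real.

\begin{prop}\label{two}
For $i=1,2$, let $f_i$ be homogeneous of weight one on a cone $(Y_i,\Delta_i,\xi_i)$, and let $\theta_i\geq0$. Suppose that the cones $(Y_i,\Delta_i+\theta_iD_i,\xi_i)$ are K-semistable with the same slope $\rho$, and that
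\[
\theta_1+\theta_2+\rho=1 .
\]
Then $W=\{f_1+f_2=0\}$ is K-semistable with slope $\rho$. If the data are rational, both $\theta_i>0$, and both pairs are K-polystable, then $W$ is K-polystable.
\end{prop}

\begin{proof}
Write $Z=Y_1\times Y_2$, with boundary $\Delta=\Delta_1+\Delta_2$. Let $T_i$ be the tori, $R_i$ the rings, and $\chi_i$ the weight of $f_i$.

\emph{Step 1. $W$ is a Fano cone.} By \eqref{lich}, the pair $(Z,\Delta+\sum(\theta_i+\rho)D_i)$ is log canonical. So every divisorial valuation $u$ with a centre on $Z$ satisfies
\[
A_\Delta(u)\geq(1+\rho)\min\{u(f_1),u(f_2)\}.
\]
Also $A_\Delta(u)>0$. By Bertini's theorem on a log resolution, a general member of the pencil $f_1+cf_2$ gives a plt pair. The members with $c\neq0$ are permuted transitively by $T_1$, so $(Z,\Delta+W)$ is plt. Thus $W$ is normal and connected, and $(W,\Delta_W)$ is klt. By adjunction,
\[
A_W(\xi)=(n_1+n_2)\rho+\theta_1+\theta_2-1=(n_1+n_2-1)\rho .
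\]

\emph{Step 2. Passing to the product.} The group $G=\{\chi_1=\chi_2\}\subset T_1\times T_2$ acts on $W$. Let $v$ be a $G^0$-invariant divisorial valuation on $W$, centred at the vertex, and put $t=v(f_1)=v(f_2)$.

Choose a one-parameter subgroup $\lambda$ of $T_1$ with $\langle\chi_1,\lambda\rangle\neq0$, and consider the generically finite map
\[
\pi:W\times\C^*\to Z,\qquad\pi(y_1,y_2,z)=(\lambda(z)y_1,y_2).
\]
Let $u$ be the restriction to $\C(Z)$ of the valuation $\sum g_kz^k\mapsto\min v(g_k)$. It is divisorial. It is invariant under $G^0$ and $\lambda$, and hence under $T_1\times T_2$. For $T_1\times T_2$-homogeneous $h$ we have $u(h)=v(h|_W)$.

The derivative of $f_1+f_2$ along $\lambda$ is a non-zero multiple of $f_1$. Therefore $\pi^*(K_Z+\Delta)=K_{W\times\C^*}+\Delta_W-\dv f_1$, and
\begin{equation}\label{disc}
A_\Delta(u)=A_W(v)+t .
\end{equation}
Let $v_1$ be the restriction of $u$ to $\C(Y_1)$. It agrees with $v$ on homogeneous elements of $R_1$.

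\emph{Step 3. The weight estimate.} Choose $e_j\in R_1$ as in \eqref{free}, for $v_1$ and $f_1$, of weights $\alpha_j$. The ring of $W$ is $R=\bigoplus_je_jR_2$, so $F_W=F^eF_2$.

A character $\gamma$ of $G$ is the class of a pair $(\alpha,\beta)$ modulo $(\chi_1,-\chi_2)$. Its weight space is a finite sum
\[
R_\gamma=\bigoplus_je_jR_{2,\beta_j},
\]
over those $j$ with $\alpha_j=\alpha+k_j\chi_1$ for some $k_j\in\Z$, where $\beta_j=\beta-k_j\chi_2$. Since $f_2=-f_1$ on $W$, restriction to $W$ identifies $R_\gamma$ with
\[
V=\bigoplus_j\big(e_jf_1^{-k_j}\big)\,U_j\subset\C(Z),\qquad U_j=f_2^{k_j}R_{2,\beta_j}.
\]
All elements of $V$ have weight $(\alpha,\beta)$, so this identification carries $u$ to $v$.

Order the indices so that $k_j$ is non-decreasing. Then the $U_j$ are nested. The elements $e_jf_1^{-k_j}$ have independent initial forms, by the choice of the $e_j$. Apply Lemma~\ref{stair} with $B=Y_1$. By \eqref{shift}, the contributions $\mp k_jt$ of $f_1^{-k_j}$ and $f_2^{k_j}$ cancel, leaving
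\[
w_v(R_\gamma)\leq\sum_j\big(v_1(e_j)\dim R_{2,\beta_j}+w_{u/B}(R_{2,\beta_j})\big).
\]
Multiply by $\tau e^{-\tau|\gamma|}/F_W(\tau)$ and sum over $\gamma$. Using \eqref{free}, we obtain
\begin{equation}\label{fubini}
S_G(v)\leq S(v_1)-t+S(u/B).
\end{equation}

\emph{Step 4. Semistability.} Proposition~\ref{relative}, applied to each of the two pairs, gives
\begin{equation}\label{both}
\begin{aligned}
\rho S(v_1)&\leq A_{\Delta_1}(v_1)-\theta_1t,\\
\rho S(u/B)&\leq A_\Delta(u)-A_{\Delta_1}(v_1)-\theta_2t .
\end{aligned}
\end{equation}
Combining these with \eqref{fubini} and \eqref{disc},
\[
\rho S_G(v)\leq A_\Delta(u)-(\theta_1+\theta_2+\rho)t=A_W(v).
\]
So $W$ is K-semistable by Proposition~\ref{criterion}.

\emph{Step 5. Polystability.} Take $T_i$ to be a maximal torus of automorphisms of the $i$th pair. As $\theta_i>0$, it preserves $D_i$, so $f_i$ is still homogeneous. Suppose that $v$ is $G$-invariant and $A_W(v)=\rho S(v)$. Then equality holds twice in \eqref{both}. By Theorem~\ref{poly}(1), $v_1=\wt_{\eta_1}$.

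Choose an equivariant birational map $Y_1\dashrightarrow B'\times T_1$, and let $u'$ be the restriction of $u$ to $\C(B'\times Y_2)$. By invariance, $u$ is the monomial extension of $u'$ with weights $\eta_1$. Hence $A(u/B)=A(u'/B')$ and $S(u/B)=S(u'/B')$.

Now $u'$ is trivial on $\C(B')$, so it is a valuation on the base change of $Y_2$ to this field. An extension to the algebraic closure has the same log discrepancy and no smaller $S$. So it too has $A=\rho S$, and $u'=\wt_{\eta_2}$ by Theorem~\ref{poly}(1).

Thus $u=\wt_\eta$, where $\eta=(\eta_1,\eta_2)$ and $\chi_1(\eta_1)=t=\chi_2(\eta_2)$. The identification in Step 3 shows that $v=\wt_\eta$ on $W$. Theorem~\ref{poly}(2) now applies.
\end{proof}

\begin{prop}\label{many}
Proposition~\ref{two} holds for any number $r\geq2$ of summands, under the condition $\theta_1+\dots+\theta_r+\rho=1$.
\end{prop}

\begin{proof}
We replace the summands by lines, one at a time. Let $z_i$ be coordinates of weight one, and put $c_i=1-\rho-\theta_i=\sum_{j\neq i}\theta_j$. Let
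\[
W_k=\{z_1+\dots+z_k+f_{k+1}+\dots+f_r=0\},
\]
with the boundary induced by $\sum_{i\leq k}c_i\{z_i=0\}+\sum_{i>k}\Delta_i$.

Write the equation of $W_{k-1}$ as $f_k+g=0$, where $g$ is a function on the product $Y'$ of the other factors. Adding $c_k\dv g$ to the boundary of $Y'$ gives a pair isomorphic to $W_k$. Since $\theta_k+c_k+\rho=1$, Proposition~\ref{two} passes the conclusion from $W_k$ to $W_{k-1}$.

It remains to treat the hyperplane arrangement $W_r\cong\C^{r-1}$. This case is due to Fujita \cite{Fu}; we include the short argument. Let $v$ be a divisorial valuation invariant under scaling. After twisting and relabelling, $\min v(z_i)=v(z_r)=0$.

Let $\rho'=\rho+\min\theta_i$. The pair $(\C^{r-1},(1-\rho')\sum_{i<r}\{z_i=0\})$ is K-semistable with slope $\rho'$, by Proposition~\ref{criterion} for the full torus. As $c_i\leq1-\rho'$, Proposition~\ref{relative} gives
\[
A_{\C^{r-1}}(v)-\sum c_iv(z_i)\geq\rho'S(v)\geq\rho S(v).
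\]
So $W_r$ is klt and K-semistable. If all $\theta_i>0$, then equality forces $S(v)=0$, so the twisted $v$ is trivial. Then $W_r$ is K-polystable by Theorem~\ref{poly}(2).
\end{proof}

In the setting of Theorem~\ref{main}, each pair has slope $\rho$, and $\sum\theta_i=1-\rho$. So Proposition~\ref{many} proves part (2), and sufficiency in part (1).

\section{The Normalized Volume of a Sum}

Let $f$ vanish at a klt point of $(Y,\Delta)$, and put $c_f=\lct(f)\leq1$. For $0\leq\theta<c_f$, let $v_\theta$ be the minimizer for $\Delta+\theta\dv f$, scaled so that $v_\theta(f)=1$. Put
\[
q_f(\theta)=\big(A_\Delta(v_\theta)-\theta\big)/n .
\]

\begin{lem}\label{convex}
Write $q=q_f(\theta)$. Whenever $\theta+\epsilon\geq0$,
\[
\Theta_f(\theta)\,(1-\epsilon/q)\leq\Theta_f(\theta+\epsilon)\leq\Theta_f(\theta)\,e^{-\epsilon/q}.
\]
Consequently $\log\Theta_f$ is differentiable on $[0,c_f)$ with derivative $-1/q_f$, and $q_f(\theta)\leq c_f-\theta$. The function $\Theta_f$ is continuous on $[0,\infty)$, and $\Theta_f(\theta)/(1-\theta)$ is non-increasing on $[0,1)$.
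\end{lem}

\begin{proof}
For the upper bound, test with $v_\theta$ and use $(1-\epsilon/nq)^n\leq e^{-\epsilon/q}$. If $\epsilon\geq nq$, the pair is not klt.

For the lower bound we may assume $\epsilon<q$. By Theorem~\ref{known}(2) and (3), we may also assume that $(Y,\Delta+\theta\dv f,\xi)$ is a K-semistable cone of slope $q$, with $f$ of weight one. Let $v$ be a $T$-invariant divisorial valuation and $t=v(f)$. By Proposition~\ref{relative} and \eqref{free},
\[
A_{\Delta+(\theta+\epsilon)\dv f}(v)\geq qS^e(v)+(q-\epsilon)t .
\]
In particular the new pair is klt. As in Proposition~\ref{criterion}, its normalized volume is the infimum over such $v$ centred at the vertex.

For these $v$ we have $\sum e^{-\tau v(e_j)}\sim t\vol(v)\tau^{1-n}$. Lemma~\ref{jensen}, applied to the $e_j$, gives
\[
t\vol(v)\geq\Big(\frac{n-1}{S^e(v)}\Big)^{n-1}\vol(\xi).
\]
For $n=1$ this reads $t\vol(v)=\vol(\xi)$. By the arithmetic-geometric mean inequality,
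\[
A(v)^n\vol(v)\geq n^nq^{n-1}(q-\epsilon)\vol(\xi),
\]
which is the lower bound.

The two bounds give the derivative. Taking $\theta+\epsilon=c_f$ in the lower bound gives $q\leq c_f-\theta$. Integrating this estimate for the derivative shows that $\Theta_f\to0$ at $c_f$, and that $\Theta_f(\theta)/(1-\theta)$ is non-increasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formula}]
Write $f_1=f$ and $f_2=g$, on germs $(Y_i,\Delta_i)$ of dimension $n_i$. Fix $c<\min\{1,c_f+c_g\}$, and let $(\theta_1,\theta_2)$ attain $P(c)$. Put $q_i=q_{f_i}(\theta_i)$ and $Q=Q(c)=\max q_i$. By Lemma~\ref{convex} and maximality, $q_i=Q$ whenever $\theta_i>0$. Multiplying the upper bounds of that lemma gives
\begin{equation}\label{super}
P(c+\epsilon)\leq P(c)\,e^{-\epsilon/Q}.
\end{equation}

Rescale the two minimizers so that their cones $Y_{1,0}$ and $Y_{2,0}$ have slope $Q$. Then $f_i$ has weight $Q/q_i\geq1$, with equality if $\theta_i>0$. Let $u$ be the product valuation. We have $u(f\oplus g)=1$, and the log discrepancy of $u$ for $\Delta_1+\Delta_2+c\dv(f\oplus g)$ is $(n_1+n_2)Q$. Volumes multiply, so testing with $u$ gives
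\begin{equation}\label{upper}
\Theta_{f\oplus g}(c)\leq P(c).
\end{equation}

\emph{We claim that equality holds, with $u$ a minimizer, if $Q\leq1-c$.} By Theorem~\ref{known}(3), it suffices to show that $Y_{1,0}\times Y_{2,0}$ is K-semistable with the boundary obtained by adding $c\dv\ini_u(f\oplus g)$. There are two cases.

Suppose first that $f$ and $g$ both have weight one. The pair is then the sum $\{\ini f+\ini g+z=0\}$, whose third summand is $(\C,c\{0\})$. Apply Proposition~\ref{many} with $\theta_3=1-c-Q$.

Suppose instead that $g$ has larger weight. Then $\theta_1=c$, $\theta_2=0$ and $\ini_u(f\oplus g)=\ini f$. The pair is the sum $\{\ini f+z=0\}$, whose second summand is $Y_{2,0}\times(\C,c\{0\})$ with the function $z$. The cone $Y_{2,0}\times(\C,(1-Q)\{0\})$ is K-semistable with slope $Q$, by Propositions~\ref{criterion} and~\ref{relative}. Indeed, for an invariant valuation the line adds $Qv(z)$ to $A$ and $v(z)$ to $S$. So Proposition~\ref{two} applies, with coefficients $c$ and $1-c-Q$. This proves the claim.

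By \eqref{upper} and the monotonicity in Lemma~\ref{convex}, the left side of the formula is at most the right side. For the reverse inequality, let $c'\in[0,c]$ minimize $P(c')/(1-c')$.

If $c'>0$, then \eqref{super} with $\epsilon<0$ shows that $Q(c')\leq1-c'$. If $c'=0$, this holds by Lemma~\ref{convex}. So $\Theta_{f\oplus g}(c')=P(c')$ by the claim, and we are done if $c'=c$.

If $c'<c$, then \eqref{super} with $\epsilon>0$ forces $Q(c')=1-c'$. As $u$ is the minimizer, $q_{f\oplus g}(c')=1-c'$. The lower bound in Lemma~\ref{convex} now gives
\[
\Theta_{f\oplus g}(c)\geq P(c')\,\frac{1-c}{1-c'} .
\]

If $c_f+c_g\leq c<1$, both sides vanish, because $P(c')\to0$ as $c'\to c_f+c_g$. The formula for $W$ follows from Theorem~\ref{known}(4).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Suppose that $W$ is K-semistable. Then $\rho\leq1$ by \eqref{lich}, and $\Theta(W,\Delta_W)=\rho^n\prod\vol(\xi_i)$. Use Theorem~\ref{known}(4), the monotonicity in Lemma~\ref{convex}, and \eqref{upper} repeatedly. We find $\theta_i'\geq0$ with $\sum\theta_i'=1-\rho$ such that
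\[
\rho^{n+1}\prod\vol(\xi_i)\leq\prod\Theta_{f_i}(\theta_i')\leq\prod\Big(\frac{A_i-\theta'_i}{n_i}\Big)^{n_i}\vol(\xi_i).
\]
We have $\sum(A_i-\theta_i')=(n+1)\rho$. By the arithmetic-geometric mean inequality, equality holds throughout and $A_i-\theta_i'=n_i\rho$. Thus $\theta_i=\theta_i'\geq0$, and $\wt_{\xi_i}$ is the minimizer for $\Delta_i+\theta_iD_i$.
\end{proof}

\section{Applications and Examples}

Let $f=f_1+\dots+f_r$, with $r\geq2$, be a weighted homogeneous polynomial of degree one on $\C^{n+1}$, with rational weights $q_0,\dots,q_n$ and an isolated singularity. Suppose that the $f_i$ involve disjoint sets of one or two variables, and that $\rho=(\sum q_j-1)/n>0$. For a summand with two weights $q,q'$, we have $\theta_i=q+q'-2\rho$.

\begin{cor}\label{binary}
The link of $f$ carries a Sasaki--Einstein metric, with Reeb field proportional to the weights, provided that
\begin{enumerate}
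\item $q_j>\rho$ for all $j$;
\item $(1-\theta_i)\deg h>\rho$ for every irreducible factor $h$ of every two-variable summand $f_i$.
\end{enumerate}
Conversely, if such a metric exists, then these inequalities hold with $\geq$.
\end{cor}

\begin{proof}
For a one-variable summand, $\theta_i=q-\rho$, and the pair is a polystable cone whenever $\theta_i\geq0$.

On $\C^2$, a divisorial valuation invariant under the Reeb flow is, up to scaling and twisting, trivial or $\ord_h$ with $h$ irreducible and weighted homogeneous. For the latter,
\[
A=1-\theta_i\ord_hf_i,\qquad S=1/\deg h .
\]
The polynomial $f_i$ is reduced, and $\deg h\geq\min\{q,q'\}$. So (1) and (2) give $\theta_i>0$ and $A>\rho S$ for all $h$. The pair is then K-polystable by Proposition~\ref{criterion} and Theorem~\ref{poly}(2). Theorem~\ref{main}(2) and \cite{CS2} give the metric.

The converse follows from \cite{CS1}, Theorem~\ref{main}(1) and Proposition~\ref{relative}.
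\end{proof}

Condition (1) is the Lichnerowicz bound, and for $\sum x_i^{a_i}$ we recover the existence theorem of \cite{LST}. For $u^2+v^2+z^p+zw^q$ we recover the inequalities $3(p-1)>p+q-1$ and $2pq+1>p^2+q$ of \cite{CS2}.

Theorem~\ref{formula} is equally explicit. From $\Theta_{x^a}(\theta)=1-a\theta$, it gives $\Theta_{x^2+y^3}(c)=1-2c$ for $c\leq\frac16$, and $\frac32(\frac56-c)^2$ for $\frac16\leq c\leq\frac56$. For the surface $x^2+y^2+z^{k+1}=0$ it gives $\Theta=1/(k+1)$, as expected for a quotient of order $k+1$.

We turn to Theorem~\ref{top}. If $H$ is the middle homology of the Milnor fibre of an isolated singularity, with monodromy $\mu$, then the middle homology of the link is $\coker(\mu-1)$ \cite{Mi}. Under sums, $H$, $\mu$ and, up to sign, the Seifert form are tensor products \cite{ST,Sa}. Our summands are
\[
g_{a,b}=y(x^a+y^b),\qquad q_x=\frac{b}{a(b+1)},\quad q_y=\frac1{b+1}.
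\]
Put $c=\gcd(a,b)$ and $d=a(b+1)/c$. The geometric monodromy of $g_{a,b}$ has order $d$.

\begin{lem}\label{homology}
Let $\mu$ be an automorphism of a lattice $H$, of finite order prime to $d$, with $\coker(\mu-1)\cong\Z^k$. After tensoring with the monodromy of $g_{a,b}$, the cokernel becomes $\Z^{ck}$.
\end{lem}

\begin{proof}
The group $\Z/d$ acts freely on the Milnor fibre $M$ of $g_{a,b}$, except on the orbit $\{x=0\}$ of size $b+1$. The quotient is a sphere with $c+1$ punctures. It retracts onto a wedge of $c$ circles based at the image of that orbit. Writing $\Lambda_j=\Z[t]/(t^j-1)$, we obtain an exact sequence
\[
0\to H_1(M)\to\Lambda_d^{\oplus c}\to I\to0,\qquad I=\ker(\Lambda_{b+1}\to\Z).
\]

For a module $N$, let $C(N)$ and $K(N)$ be the cokernel and kernel of $\mu\otimes t-1$ on $H\otimes N$. If $j$ divides $d$, then $\mu^j-1$ and $\mu-1$ have the same image and kernel. So the augmentation $\Lambda_j\to\Z$ induces an isomorphism on $C$. On $K\cong\ker(\mu-1)$ it induces multiplication by $j$.

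The snake lemma now shows that $K(I)=0$ and $C(I)$ is finite. Applying it once more, $C(H_1(M))$ is a subgroup of finite index in $C(\Lambda_d)^{\oplus c}\cong\Z^{ck}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{top}]
On a compact Sasakian manifold of dimension $2m+1$ with $m$ odd, $b_m$ is even \cite{BG}. This gives necessity.

For existence we follow \cite{LST} in adding many nearly equal small weights to weights summing to one. Let $\beta$ be a large integer, and make the following choices.
\begin{itemize}
\item If $m$ is even, let $f_0=u^2+v^2$, $c=k$, $l=m/2$, and take $\beta$ odd.
\item If $m$ is odd, let $f_0=u^2+v^3+w^6$, $c=k/2$, $l=(m-1)/2$, and take $\beta$ divisible by $6$.
\end{itemize}
Put $a=c(\beta+1)$ and $b=c\beta$. Choose distinct primes $p_j,p_j'$, for $2\leq j\leq l$, with $a+1<p_j<p_j'$ and $p_j'/a\to1$ as $\beta\to\infty$. This is possible by the prime number theorem. In $m+2$ variables, define
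\[
f=f_0\oplus g_{a,b}\oplus g_{p_2',\,p_2-1}\oplus\dots\oplus g_{p_l',\,p_l-1}.
\]

The weights of $f_0$ sum to one, and the other $2l$ weights are asymptotic to $1/a$. Hence $a\rho\to2l/(m+1)<1$, and $\theta_i\to0$ for the two-variable summands. So Corollary~\ref{binary} applies for large $\beta$, with $f_0$ split into one-variable summands. The volume of the resulting metric, relative to the round sphere, is
\[
\rho^{m+1}\big/\textstyle\prod q_j=O(a^{2l-m-1})\to0 .
\]

It remains to identify the link $L$. For $m$ even, the monodromy of $f_0$ is the identity of $\Z$. For $m$ odd it has order $6$ and cokernel $\Z^2$, since the link of $f_0$ is a circle bundle of Euler number $-1$ over a torus. The other summands have orders $(\beta+1)(c\beta+1)$ and $p_jp_j'$. All these orders are pairwise coprime, so Lemma~\ref{homology} gives $H_m(L)\cong\Z^k$.

The Milnor fibre of $f$ is a parallelizable handlebody of dimension $2m+2$, with handles of index $m+1$. Since $H_m(L)$ is free, its intersection form is the sum of a unimodular form and the radical $\ker(\mu-1)\cong\Z^k$.

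We claim that spheres representing classes in the radical have trivial normal bundle. For $m$ odd, this holds because the bundle is stably trivial with Euler number zero. For $m$ even, it suffices that the Seifert form $\ell$ have $\ell(x,x)$ even on the radical \cite{Du}.

By coprimality of the orders, the radical is the tensor product of the radicals of the summands, and on each of these $\ell$ is symmetric. So it is enough to check evenness for $g_{a,b}$. Its radical is generated by the boundary curves $K_1,\dots,K_c$ of the branches of $x^a+y^b$. Each branch meets $\{y=0\}$ with multiplicity $\beta+1$, and every other branch with multiplicity $\beta(\beta+1)$. Therefore
\[
\pm\ell(K_j,K_j)=(\beta+1)\big(1+(c-1)\beta\big),
\]
which is even because $\beta$ is odd. This proves the claim.

By Wall's classification \cite{Wa}, the Milnor fibre is a boundary connected sum of $k$ copies of $S^{m+1}\times D^{m+1}$ and a parallelizable manifold bounded by a homotopy sphere $\Sigma$. Thus $L=\Sigma\,\#\,k(S^m\times S^{m+1})$, which is homeomorphic to $\#k(S^m\times S^{m+1})$. There are only finitely many homotopy spheres in this dimension, so one of them occurs for infinitely many $\beta$.
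\end{proof}

The volume is locally constant on the moduli space of Einstein metrics with a given Einstein constant. So each manifold $\Sigma\,\#\,k(S^m\times S^{m+1})$ in Theorem~\ref{top} has an Einstein moduli space with infinitely many components.

\end{document}
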